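\documentclass[12pt]{article}
\usepackage{amsmath, amsfonts, amsthm, amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\hd}{\dim_{\mathrm{H}}}
\newcommand{\dd}{\dim_{\mathrm{dyn}}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\i}{\mathbf{i}}
\renewcommand{\j}{\mathbf{j}}

\allowdisplaybreaks

\title{Diophantine dimension drop and large dimension gaps\\ for self-affine sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study strongly separated self-affine sets generated by diagonal and generalised permutation matrices. Our main result is a linear one-parameter family of such sets in $\R^4$ whose Hausdorff dimension depends on how well the parameter is approximated by rationals. The dimension at every irrational algebraic parameter exceeds, by a fixed amount, the dimension at every rational or Liouville parameter. Thus the Hausdorff dimension of a self-affine set is not lower semicontinuous, and it is not determined by the linear parts and the exact overlaps, even under exponential separation. We also show that in $\R^d$ the dimension of the set can exceed that of every invariant measure by $d-O(\sqrt d)$, even for irreducible systems. For Bara\'nski sponges the order of the error term is optimal, which answers a question of Das and Simmons.
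\end{abstract}

\section{Introduction}

\subsection{Invariant measures and dimensions of self-affine sets}

The standard way to compute the Hausdorff dimension of a self-affine set is to exhaust it by invariant measures. This works for the classical carpets and sponges \cite{LG,KP,Ba}. Fraser, Jordan and Jurga \cite{FJJ} pursued it for planar systems of diagonal and anti-diagonal matrices. They proved exact dimensionality and a Ledrappier--Young formula for the K\"aenm\"aki measure, with the aim of finding an ergodic measure of maximal dimension. Feng \cite{Fe} later proved both properties for all ergodic measures on all self-affine sets. Under strong irreducibility and separation hypotheses the method has been carried through in the plane \cite{BHR,HR}, in $\R^3$ \cite{Ra1,MS}, and recently in higher dimensions \cite{LPZ}.

Two general expectations have grown out of this work. The first is that only exact overlaps matter. For self-similar systems on the line this was proved under exponential separation by Hochman \cite{Ho}, and recently in full \cite{KK,OA}. Rapaport \cite{Ra2} has shown that a non-degenerate diagonal system has the dimension predicted by Falconer \cite{Fa} if its coordinate systems have no exact overlaps. One would therefore expect the dimension in general to be a function of the linear parts and the exact overlaps of the system and its quotients. The second expectation is that a small perturbation can raise the dimension abruptly but cannot lower it abruptly. For each ergodic measure this is a theorem: its dimension is lower semicontinuous in the translations \cite{Fe}.

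Invariant measures do not tell the whole story, however. Das and Simmons \cite{DS} found a sponge in $\R^3$ whose Hausdorff dimension is strictly larger than the supremum of the dimensions of its invariant measures. Their construction is perturbative, and they asked how large this gap can be, in particular as the ambient dimension grows.

In this paper we show that both expectations are false, and that the gap can be almost the whole ambient dimension. Throughout, the dimension of a Borel probability measure $\mu$ is
\[
\dim\mu=\inf\{\hd E : E \text{ is Borel and } \mu(E)=1\}.
\]

\subsection{Our class of self-affine sets}

Let $\I$ be a finite alphabet and let $\{S_i\}_{i\in\I}$ be an iterated function system (IFS) of affine contractions mapping $[0,1]^d$ into itself. The linear parts will always be \emph{generalised permutation matrices}, that is, they have exactly one non-zero entry in each row and column. For $d=2$ these are the matrices considered in \cite{FJJ}. We write $F$ for the attractor, $S_\i=S_{i_1}\circ\cdots\circ S_{i_n}$ for a word $\i=(i_1,\dots,i_n)$, and $\Pi:\I^\N\to F$ for the coding map. The \emph{dynamical dimension} of the system is
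\[
\dd F=\sup\{\dim (m\circ\Pi^{-1}) : m \text{ is a shift invariant probability measure}\}.
\]
The system is \emph{strongly separated} if the sets $S_i(F)$ are pairwise disjoint. It is \emph{irreducible} if the linear parts have no common invariant subspace other than $\{0\}$ and $\R^d$.

Suppose that the linear parts are diagonal. For $J\subseteq\{1,\dots,d\}$, each $S_\i$ then induces a map $S_\i^J$ on $\R^J$. An \emph{exact overlap} is a triple $(J,\i,\j)$ with $\i\neq\j$ and $S_\i^J=S_\j^J$. We call the system \emph{exponentially separated} (apart from exact overlaps) if there is $c>0$ such that, for every axis $j$ and all words $\i,\j$ of the same length $n$, the maps $S_\i^{\{j\}}$ and $S_\j^{\{j\}}$ either coincide or have coefficients differing by at least $c^n$. We call $F$ a \emph{Bara\'nski sponge} if, for every $j$, any two of the maps $S_i^{\{j\}}$, $i\in\I$, either coincide or send $(0,1)$ to disjoint intervals.

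\subsection{Entropy and Lyapunov exponents}

Let $h$ be a function on the subsets of $\{1,\dots,d\}$ with $h(\emptyset)=0$. For $y\in[0,\infty)^d$ put
\[
\widehat h(y)=\int_0^\infty h(\{j: y_j>t\})\,dt .
\]
This extension is positively homogeneous and satisfies $\widehat h(\mathbf 1_J)=h(J)$. It is linear if $h$ is additive, and increasing in each $y_j$ if $h$ is increasing. If $h$ is supermodular then $\widehat h$ is superadditive, see \cite{Lo}. For $L\in(0,\infty)^d$ we write $1/L=(1/L_1,\dots,1/L_d)$.

Let $F$ be a Bara\'nski sponge and let $p$ be a probability vector on $\I$. Choose $i$ at random according to $p$. Let $h_p(J)$ be the Shannon entropy of the random map $S_i^J$, and let $\chi_j(p)$ be the expectation of $-\log|(S_i^{\{j\}})'|$. Write $\chi(p)=(\chi_1(p),\dots,\chi_d(p))$. The Ledrappier--Young formula takes the following form, see \cite[Theorem 2.11]{FH} and \cite[Section 2]{DS}.

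\begin{prop}\label{LY}
The projection to $F$ of the Bernoulli measure with weights $p$ has dimension $\widehat{h_p}(1/\chi(p))$.
\end{prop}

\subsection{Description of the construction}\label{construction}

All our examples are built as follows. Fix a finite set $\T$ of \emph{types}, and exponents $\chi_{\tau,j}>0$ and $0\leq h_{\tau,j}\leq\chi_{\tau,j}$ for each $\tau\in\T$ and each axis $j$. Let $M$ be a large integer. On the $j$th axis choose, for each $\tau$, a collection of $N_{\tau,j}$ closed subintervals of $[0,1]$ of length $M^{-\chi_{\tau,j}}$, where
\[
\frac{M^{h_{\tau,j}}}{4|\T|}\leq N_{\tau,j}\leq M^{h_{\tau,j}} ,
\]
so that all the intervals on this axis are pairwise disjoint. There is room for this if, for example, $N_{\tau,j}$ is the smallest value allowed. A \emph{letter of type $\tau$} is a choice of one of the intervals belonging to $\tau$ on each axis, and these intervals are its \emph{digits}. The corresponding map is the affine map with positive diagonal linear part which sends the unit cube onto the product of the digits. The attractor $F$ is a strongly separated Bara\'nski sponge.

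Given a sequence of types $(\tau_n)_{n\geq1}$ and $s>0$, put
\[
L_j(n)=\sum_{l\leq n}\chi_{\tau_l,j},\qquad n_j(s)=\min\{n: L_j(n)\geq s\},\qquad E_j(s)=\sum_{l\leq n_j(s)}h_{\tau_l,j}.
\]
Given a probability vector $\theta$ on $\T$, put
\[
f_j(\theta)=\frac{\sum_\tau\theta_\tau h_{\tau,j}}{\sum_\tau\theta_\tau\chi_{\tau,j}} .
\]

\begin{lma}\label{basic}
There is a constant $C$, independent of $M$, such that
\begin{enumerate}
\item[(i)] $\hd F\geq\liminf_{s\to\infty}\frac1s\sum_jE_j(s)-C/\log M$ for every sequence of types;
\item[(ii)] $\dd F\leq\max_\theta\sum_jf_j(\theta)+C/\log M$.
\end{enumerate}
\end{lma}

\begin{proof}
Fix a sequence of types. The $j$th sides of the level $n$ boxes with these types are pairwise disjoint intervals of length $M^{-L_j(n)}$, indexed by the $j$th digits of the first $n$ letters. Taking $n=n_j(s)$ and $n=n_j(s)-1$ gives two facts about points with this sequence of types.
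\begin{enumerate}
\item[(a)] Their $j$th coordinates are covered by $M^{E_j(s)}$ intervals of length $M^{-s}$.
\item[(b)] Confining the $j$th coordinate to an interval of length $M^{-s}$ leaves at most three possibilities for the $j$th digits of the first $n_j(s)-1$ letters.
\end{enumerate}

For (i), choose all digits independently and uniformly. Since $n_j(s)=O(s)$, fact (b) shows that the resulting measure gives a cube of side $M^{-s}$ mass at most $e^{Cs}M^{-\sum_jE_j(s)+O(1)}$. Now apply the mass distribution principle.

For (ii), let $\alpha$ be the maximum. For $s\in\N$, let $F_s$ be the set of points whose types satisfy $\sum_jE_j(s)\leq(\alpha+1/\log M)s$. This condition and the covers in (a) depend only on the first $O(s)$ types, so $F_s$ is covered by $e^{Cs}M^{\alpha s}$ cubes of side $M^{-s}$. Hence $\liminf_sF_s$ has Hausdorff dimension at most $\alpha+C/\log M$. For any invariant measure, the ergodic theorem shows that almost surely the frequencies of the types converge to some $\theta$, and then $E_j(s)/s\to f_j(\theta)$. So $\liminf_sF_s$ has full measure.
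\end{proof}

\section{Results}

Write $\|x\|$ for the distance from $x$ to $\Z$, and define the Diophantine exponent
\[
\kappa(u)=\sup\{v : \|qu\|<q^{-v}\text{ for infinitely many }q\in\N\}.
\]
Then $\kappa(u)=1$ for Lebesgue almost all $u$ and, by Roth's theorem, for all irrational algebraic $u$. We have $\kappa(u)=\infty$ exactly for rational and Liouville numbers. By the Jarn\'ik--Besicovitch theorem, $\{\kappa\geq v\}$ has Hausdorff dimension $2/(1+v)$ for $v\geq1$. See \cite{Bu} for these facts.

\begin{thm}\label{main}
For every $\epsilon>0$ there are $\kappa_0<\infty$ and a family of strongly separated diagonal IFSs on $\R^4$, indexed by $u\in[0,1]$, with the following properties. The linear parts do not depend on $u$, the translations are affine functions of $u$, and the attractors $F_u$ satisfy:
\begin{enumerate}
\item[(i)] if $\kappa(u)=1$ then $\hd F_u\geq2+10^{-8}$;
\item[(ii)] if $\kappa(u)>\kappa_0$ then $\hd F_u\leq2+\epsilon$;
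\item[(iii)] $\dd F_u\leq2+\epsilon$ for every $u$.
\end{enumerate}
Moreover, all irrational parameters give the same exact overlaps, and the system is exponentially separated whenever $\kappa(u)<\infty$.
\end{thm}

We have not tried to optimise the constant $10^{-8}$. The theorem has the following consequences.

\begin{cor}\label{consequences}
Take $\epsilon<10^{-8}$ in Theorem \ref{main}.
\begin{enumerate}
\item[(i)] The function $u\mapsto\hd F_u$ is nowhere continuous, and it fails to be lower semicontinuous at almost every $u$.
\item[(ii)] There are two strongly separated, exponentially separated diagonal IFSs with the same linear parts and the same exact overlaps whose attractors have different Hausdorff dimensions.
\item[(iii)] The parameters at which the dimension is at most $2+\epsilon$ form a Lebesgue null set which is residual and has positive Hausdorff dimension.
\end{enumerate}
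\end{cor}

\begin{proof}
Part (i) holds because the rationals are dense and $\{\kappa=1\}$ has full measure. By the Jarn\'ik--Besicovitch theorem, $\{\kappa_0<\kappa<\infty\}$ has positive dimension. Comparing a parameter in this set with $\sqrt2-1$ gives (ii). Since the Liouville numbers are residual, (iii) also follows.
\end{proof}

There is no conflict with \cite{Ra2}, because our coordinate systems do have exact overlaps. The point is that the dimension changes while these overlaps stay the same. A strongly separated self-affine set is a repeller of an expanding map, so the Hausdorff dimension of smooth repellers is not lower semicontinuous either. The closest earlier construction that we know is the recent example \cite{Box} of self-affine sets without a box dimension, which also come from a parametrised family of overlapping systems. Our lower bounds use non-stationary product measures which are periodic in the logarithm of time, an idea due to Das and Simmons \cite{DS}. Our upper bounds select a scale by averaging, in the spirit of Kenyon and Peres \cite{KP}.

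We next turn to the size of the gap between $\hd F$ and $\dd F$.

\begin{thm}\label{gap}
Let $d\geq3$. In each of the following statements $F\subset\R^d$ is strongly separated, and it may be taken either to be a Bara\'nski sponge or to be generated by an irreducible system of generalised permutation matrices.
\begin{enumerate}
\item[(i)] There is a self-affine set $F$ with $\dd F<\hd F$.
\item[(ii)] If $a\geq2$ and $b\geq1$ are integers with $ab>d$, and $\epsilon>0$, then there is a self-affine set $F$ with
\[
\dd F\leq a-1+\epsilon\qquad\text{and}\qquad\hd F\geq d-b-\epsilon .
\]
\end{enumerate}
\end{thm}

For Bara\'nski sponges, part (i) is the theorem of Das and Simmons, of which we obtain a short proof. The irreducible version shows that the higher dimensional analogues of the sets in \cite{FJJ} need not carry an ergodic measure of maximal dimension. With $a=2$, part (ii) gives sets of dimension almost $\lceil d/2\rceil-1$ on which every invariant measure has dimension at most $1+\epsilon$. In the other direction we have the following bound.

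\begin{thm}\label{converse}
Let $F\subset\R^d$ be a Bara\'nski sponge and let $k\leq d$ be a positive integer with $k\geq\dd F$. Then
\[
\hd F\leq d-\frac dk\left(1-\frac{\dd F}{k}\right).
\]
\end{thm}

Together these theorems give the asymptotic size of the maximal gap.

\begin{cor}\label{mdg}
For $d\geq3$, let $\mathrm{MDG}(d)$ be the supremum of $\hd F-\dd F$ over all Bara\'nski sponges in $\R^d$. Then
\[
d-2\sqrt d-1\ \leq\ \mathrm{MDG}(d)\ \leq\ d-\sqrt d+1 .
\]
\end{cor}

\begin{proof}
For the lower bound take $a=b=\lfloor\sqrt d\rfloor+1$ in Theorem \ref{gap}. For the upper bound let $k=\lceil\sqrt d\rceil$ and $D=\dd F$. If $D\leq k$, then Theorem \ref{converse} gives
\[
\hd F-D\leq d-\frac dk-D\Big(1-\frac d{k^2}\Big)\leq d-\frac dk .
\]
If $D>k$, then $\hd F-D\leq d-k\leq d-d/k$. Finally, $d/k>\sqrt d-1$.
\end{proof}

We do not know the correct coefficient of $\sqrt d$ in Corollary \ref{mdg}, or whether Theorem \ref{main} has an analogue in $\R^3$.

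\section{Proof of Theorem \ref{main}}

The first coordinate of $F_u$ will have digits $a+bu$ in base $M$, where $0\leq a,b<M$. Such a digit carries twice as much entropy as one step of the construction can absorb. If $u$ is far from the rationals, the surplus is stored at finer scales and fills in for later letters which carry no entropy in that coordinate. If $u$ is very close to a rational, the surplus is lost. The other three coordinates are arranged so that the ability to store entropy raises the dimension.

\subsection{Some preliminary estimates}

The next two lemmas provide the upper bounds in Theorems \ref{main} and \ref{converse}. It is important that they only use a bounded range of scales.

\begin{lma}\label{average}
Let $A\geq1$, $\alpha\geq 0$ and $\epsilon>0$. Let $\Psi$ be a $C^2$ function on $(0,\infty)^d$ with $\Psi(tL)=\Psi(L)+\alpha\log t$ for all $t>0$. Then there is $\Lambda>1$ with the following property. For $n\geq1$, let $\chi_n\in[1/A,A]^d$ and let $h_n$ be a set function with values in $[0,A]$ and $h_n(\emptyset)=0$. Put $L(n)=\chi_1+\dots+\chi_n$, and suppose that
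\begin{equation}\label{potential}
\widehat{h_{n+1}}\big(1/L(n)\big)\leq\nabla\Psi(L(n))\cdot\chi_{n+1}\qquad\text{for all }n\geq1 .
\end{equation}
Then there is $s\in[1,\Lambda]$ such that
\[
E(s):=\sum_{n\geq0}h_{n+1}(\{j:L_j(n)<s\})\leq(\alpha+\epsilon)s .
\]
\end{lma}

\begin{proof}
Let $n_*=\lceil A\Lambda\rceil$. For $s\leq\Lambda$, only terms with $n<n_*$ contribute to $E(s)$. Substituting $t=1/s$ in the terms with $n\geq1$ gives
\[
\int_1^\Lambda\frac{E(s)}{s}\,\frac{ds}{s}\leq A+\sum_{1\leq n<n_*}\widehat{h_{n+1}}\big(1/L(n)\big).
\]
The Hessian of $\Psi$ is homogeneous of degree $-2$, and $L(n)/n\in[1/A,A]^d$. So by \eqref{potential} and Taylor's theorem, the $n$th term is at most $\Psi(L(n+1))-\Psi(L(n))+O(n^{-2})$. The integral is therefore at most
\[
\Psi(L(n_*))+O(1)=\alpha\log n_*+O(1)=\alpha\log\Lambda+O(1),
\]
with constants depending only on $A$ and $\Psi$. Since $\int_1^\Lambda ds/s=\log\Lambda$, it suffices to take $\Lambda$ large.
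\end{proof}

\begin{lma}\label{cover}
Keep the notation of Lemma \ref{average}, with $n_*=\lceil A\Lambda\rceil$. Consider a diagonal IFS with attractor $F$, a number $B>1$, and a partition of $\I^\ell$ into $Q$ classes. Suppose that each class has an associated vector $\chi$ and set function $h$ such that
\begin{itemize}
\item every word in the class contracts the $j$th axis by the factor $B^{-\chi_j}$;
\item for every $J$, the words in the class induce at most $B^{h(J)}$ different maps on $\R^J$.
\end{itemize}
Suppose also that every sequence of classes satisfies the hypotheses of Lemma \ref{average}. Then $F$ is covered by cubes with sides $r_i\in[B^{-\Lambda},B^{-1}]$ such that
\[
\sum_ir_i^{\alpha+2\epsilon}\leq Q^{n_*}B^{-\epsilon}.
\]
\end{lma}

\begin{proof}
Cut each infinite word into blocks $\i_1,\i_2,\dots\in\I^\ell$. Fix the classes of the first $n_*$ blocks, which can be done in $Q^{n_*}$ ways, and take $s$ from Lemma \ref{average}. For each $n\geq0$, record the map induced by $\i_{n+1}$ on the coordinates $\{j:L_j(n)<s\}$. There are at most $B^{E(s)}$ possible records, and each confines every coordinate of the coded point to an interval of length $B^{-s}$. The corresponding cubes contribute at most $B^{E(s)-(\alpha+2\epsilon)s}\leq B^{-\epsilon}$ to the sum.
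\end{proof}

\subsection{The family}

It is enough to prove the theorem with $4\epsilon$ in place of $\epsilon$, where $\epsilon<1$. Let
\[
(c_2,c_3,c_4)=(100N,103N,105N),
\]
where $N\in\N$ is so large that $2/c_3\leq\epsilon$. We use six types, $\T=\{X,Y,Z\}\times\{0,1\}$, and apply the construction of Section \ref{construction} on the axes $2,3,4$ with the following exponents. Here $k\in\{0,1\}$.
\[
\begin{array}{c|c|c}
\tau&(\chi_{\tau,2},\chi_{\tau,3},\chi_{\tau,4})&(h_{\tau,2},h_{\tau,3},h_{\tau,4})\\ \hline
(X,k)&((1+4k)c_2,\ c_3,\ c_4)&((1+2k)c_2,\ 2,\ 0)\\
(Y,k)&((1+4k)c_2,\ c_3,\ c_4)&(2kc_2,\ c_3,\ 0)\\
(Z,k)&((1+4k)c_2,\ c_3,\ c_4)&(2kc_2,\ 0,\ c_4)
\end{array}
\]
We call a letter an $X$, $Y$ or $Z$ letter according to its type, and call it \emph{stretched} if $k=1$. We take $N_{(X,k),3}=M^2$, and label the third digits of each type $(X,k)$ by the pairs $(a,b)\in\{0,\dots,M-1\}^2$. For $Y$ and $Z$ letters we put $a=b=0$. A letter acts on the first axis by
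\[
x\mapsto\frac1M\Big(x+\frac{a+bu}{4}\Big).
\]
This defines a diagonal IFS on $[0,1]^4$ for each $u\in[0,1]$. It is strongly separated, because the system on the last three axes is.

A word of length $n$ acts on the first axis by
\begin{equation}\label{firstaxis}
x\mapsto M^{-n}\Big(x+\frac{U+uV}{4}\Big),
\end{equation}
where $U,V\in\{0,\dots,M^n-1\}$ do not depend on $u$. If $u$ is irrational, two such maps coincide exactly when their triples $(n,U,V)$ do. If $\kappa(u)<\infty$, distinct such maps of the same level are exponentially separated. On each of the other axes the maps do not depend on $u$, and distinct maps of the same level have disjoint images. This proves the last sentence of the theorem.

\subsection{The lower bound}

We prove part (i), so assume that $\kappa(u)=1$. Let $t_m=100^m$, and choose the following sequence of types. The first $100t_2$ letters have type $(Y,0)$. For each $m\geq2$:
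\begin{itemize}
\item positions in $(100t_m,101t_m]$ have type $(X,1)$;
\item positions in $(101t_m,102t_m]$ alternate between $(Y,1)$ and $(Z,1)$;
\item the interval $(102t_m,100t_{m+1}]$ is cut into pieces of length $2\cdot10^m$, each consisting of $10^m$ letters of type $(X,0)$, then $0.51\cdot10^m$ of type $(Y,0)$, then $0.49\cdot10^m$ of type $(Z,0)$.
\end{itemize}
After its initial segment, the sequence is a concatenation of \emph{groups}, each made of some number $v$ of $X$ letters followed by $v$ other letters. The number of groups starting before position $n$ is $O(\sqrt n)$. Choose all digits independently and uniformly, and let $\mu$ be the distribution of the resulting point of $F_u$.

\begin{lma}\label{storage}
For every $\gamma>0$, the first coordinate lies in any given interval of length $M^{-s}$ with probability at most $M^{-(1-\gamma)s+o(s)}$.
\end{lma}

\begin{proof}
A group occupying the positions $(n,n+2v]$ contributes $\xi=M^{-n-v}(U+uV)/4$ to the first coordinate, where $U$ and $V$ are independent and uniform on $\{0,\dots,M^v-1\}$. Since $\kappa(u)=1$, there is $c>0$ with $\|qu\|\geq cq^{-1-\gamma}$ for all $q\in\N$. So $\xi$ takes $M^{2v}$ equally likely values, and these are separated by at least $(c/4)M^{-n-2v-\gamma v}$. It follows that for $n\leq r\leq n+2v$, the probability that $\xi$ lies in a given interval of length $2M^{-r}$ is at most
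\begin{equation}\label{onegroup}
C'M^{\gamma v}M^{-(r-n)},
\end{equation}
where $C'$ depends only on $c$.

All later groups together contribute a number in $[0,M^{-n-2v}]$. Suppose that the first coordinate lies in a given interval of length $M^{-s}$, and that $n<s$. Then, given the earlier groups, $\xi$ is confined to an interval of length $2M^{-r}$ with $r=\min\{s,n+2v\}$. Multiply the bounds \eqref{onegroup} over the $O(\sqrt s)$ groups with $n<s$. For these groups the numbers $r-n$ sum to $s-O(1)$, and the numbers $v$ sum to at most $s$.
\end{proof}

To deal with the other coordinates, define for $t>0$
\[
R(t)=\frac12\sum_{m\in\Z}\big(t_m-|t-101t_m|\big)^+,
\]
and let $T(t)$ be the Lebesgue measure of $[0,t]\cap\bigcup_{m\in\Z}[100t_m,102t_m]$. Put $\eta=1/200$. Up to errors $o(n)$, the first $n$ letters include $T(n)$ stretched letters, and the numbers of $X$, $Y$ and $Z$ letters among them are respectively
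\[
\frac n2+R(n),\qquad\frac n4-\frac{R(n)}2+\eta(n-T(n)),\qquad\frac n4-\frac{R(n)}2-\eta(n-T(n)).
\]
Write $s=c_2\sigma$, $\gamma_3=1.03$ and $\gamma_4=1.05$, and define $t(\sigma)$ by $t(\sigma)+4T(t(\sigma))=\sigma$. Up to errors $o(s)$, we have $n_2(s)=t(\sigma)$, $n_3(s)=\sigma/\gamma_3$ and $n_4(s)=\sigma/\gamma_4$. Let $E_3^Y(s)$ be the part of $E_3(s)$ coming from $Y$ letters. From the table of exponents, $E_2(s)=s/2+c_2R(t(\sigma))+o(s)$, and
\begin{equation}\label{three}
E_2(s)+E_3^Y(s)+E_4(s)=s+c_2G(\sigma)+o(s),
\end{equation}
where
\[
G(\sigma)=R(t(\sigma))-\frac{\gamma_3R(\sigma/\gamma_3)+\gamma_4R(\sigma/\gamma_4)}{2}+\eta\big(\gamma_4T(\sigma/\gamma_4)-\gamma_3T(\sigma/\gamma_3)\big).
\]

\begin{lma}\label{positive}
For all $\sigma>0$ we have $G(\sigma)\geq1.9\cdot10^{-8}\,\sigma$.
\end{lma}

\begin{proof}
Since $G(100\sigma)=100G(\sigma)$, it suffices to show that $G\geq2\cdot10^{-4}$ on $[103,10300]$. Note that $T(100)=2/99$ and that $T=200/99$ on $[102,10000]$.

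If $107.1\leq\sigma\leq10300$, then $\sigma/\gamma_3$ and $\sigma/\gamma_4$ lie in $[102,10000]$, where $R$ vanishes. Hence
\[
G(\sigma)\geq\eta(\gamma_4-\gamma_3)\frac{200}{99}>2\cdot10^{-4}.
\]

Now let $103\leq\sigma\leq107.1$. With $\sigma_0=105+8/99$, the first term of $G$ equals $(5-|\sigma-\sigma_0|)/10\geq0.29$. The quantity subtracted from it is
\[
\frac{(1.03-|\sigma-104.03|)^+}{4}+\frac{(1.05-|\sigma-106.05|)^+}{4}.
\]
These two summands are simultaneously non-zero only on $[105,105.06]$, where each is at most $0.015$, so their sum is at most $0.2625$ everywhere. The last term of $G$ is at least $-\eta\gamma_3\cdot200/99>-0.011$. Thus $G(\sigma)>0.01$.
\end{proof}

Consider a cube of side $M^{-s}$. Lying in this cube imposes four conditions, which concern disjoint families of independent digits. The first is the condition in Lemma \ref{storage}, which concerns the third digits of the $X$ letters. The others come from fact (b) in the proof of Lemma \ref{basic}. They leave at most three possibilities for each of the following: the second digits before position $n_2(s)$, the third digits of the $Y$ letters before position $n_3(s)$, and the fourth digits before position $n_4(s)$. By \eqref{three} and Lemma \ref{positive}, the cube has $\mu$ measure at most
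\[
e^{Cs}M^{-(2+1.9\cdot10^{-8}-\gamma)s+o(s)},
\]
where $C$ does not depend on $M$, $u$ or $\gamma$. Applying the mass distribution principle and letting $\gamma\to0$ gives part (i), provided that $M$ is large.

\subsection{The upper bound}

Both remaining parts rest on one inequality. If $x,y,z,k\geq0$, $x+y+z=1$ and $0<n\leq\lambda$, then
\begin{equation}\label{key}
\frac{\min\{2x,1\}+y+z}{n}+\frac{x+2k}{\lambda}\ \leq\ \frac{3}{2n}+\frac{1+4k}{2\lambda}.
\end{equation}
Indeed, the left side minus the right side equals $(x-\frac12)/\lambda-|x-\frac12|/n$.

We begin with (iii). Suppose that the frequencies of the types converge, and let $x,y,z,k$ be the frequencies of $X$, $Y$, $Z$ and stretched letters. The first coordinates of points with this sequence of types are covered by $M^{s\min\{2x,1\}+o(s)}$ intervals of length $M^{-s}$, and this cover depends only on the first $\lceil s\rceil$ types. So the proof of Lemma \ref{basic}(ii) bounds $\dd F_u$ by the maximum of
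\[
\min\{2x,1\}+\frac{x+2k}{1+4k}+\Big(y+\frac{2x}{c_3}\Big)+z+\frac{C}{\log M}.
\]
By \eqref{key} with $n=1$ and $\lambda=1+4k$, this is at most $2+2\epsilon$ when $M$ is large.

For (ii), first consider a rational parameter $p/q\in[0,1]$. Let $\ell$ be the least integer such that $B=M^\ell$ satisfies $B^\epsilon\geq2q$. Partition $\I^\ell$ into $Q=6^\ell$ classes according to the sequence of types. Take a class in which the proportions of $X$, $Y$, $Z$ and stretched letters are $x,y,z,k$. Its contraction vector is
\[
\chi=(1,\ (1+4k)c_2,\ c_3,\ c_4).
\]
On the first axis the class induces at most $B^{2x}$ maps. It also induces at most $2qB$ maps, because in \eqref{firstaxis} the integer $qU+pV$ lies in $[0,2qB)$. So in Lemma \ref{cover} we may take $h$ to be the additive set function whose values on the four singletons are
\[
\min\{2x,1\}+\epsilon,\qquad(x+2k)c_2,\qquad yc_3+2,\qquad zc_4 .
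\]
A sum of $n$ contraction vectors has the form $L=(n,c_2\lambda,c_3n,c_4n)$ with $\lambda\geq n$. Hence \eqref{key} and $2/c_3\leq\epsilon$ give
\[
\widehat h(1/L)\leq\frac{3/2+2\epsilon}{n}+\frac{1+4k}{2\lambda}=\nabla\Psi(L)\cdot\chi,
\]
where
\[
\Psi(L)=\Big(\frac32+2\epsilon\Big)\log L_1+\frac12\log L_2 .
\]
Thus Lemma \ref{cover} applies with $\alpha=2+2\epsilon$, and with constants $A$, $\Lambda$ and $n_*$ which do not depend on $M$, $p$ or $q$. It covers $F_{p/q}$ by cubes of sides $r_i\in[B^{-\Lambda},B^{-1}]$ with
\begin{equation}\label{content}
\sum_ir_i^{2+4\epsilon}\leq\big(6^{n_*}M^{-\epsilon}\big)^\ell .
\end{equation}
Fix $M$ so large that $6^{n_*}M^{-\epsilon}<1$ and that (i) and (iii) hold, and put $\kappa_0=2\Lambda/\epsilon$.

Now suppose that $\kappa(u)>\kappa_0$. Then there are arbitrarily large $q$, and fractions $p/q\in[0,1]$ not necessarily in lowest terms, with $|u-p/q|<q^{-\kappa_0}$. Since $B\leq M(2q)^{1/\epsilon}$, we have $q^{-\kappa_0}\leq B^{-\Lambda}$ once $q$ is large. Points of $F_u$ and $F_{p/q}$ with the same coding are at distance at most $|u-p/q|$, so tripling the cubes in \eqref{content} gives a cover of $F_u$. As $q\to\infty$, the right side of \eqref{content} tends to zero. Therefore $\hd F_u\leq2+4\epsilon$, and the theorem is proved. \qed

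\section{Proof of Theorem \ref{gap}}

Index both the types and the axes by $\Z/d\Z$. Let $\rho$ be a large integer and let $\beta>0$, $\beta\neq1$. In the construction of Section \ref{construction} take $\chi_{j,j}=h_{j,j}=1$, and for $1\leq r\leq d-1$ take
\[
\chi_{j+r,\,j}=\rho^{\beta-r},\qquad h_{j+r,\,j}=0 .
\]
Thus letters of type $j$ fill the $j$th axis and only contract the others. For part (i) we take $\beta=d/2$. For part (ii) we take $d/a<\beta<b$.

\subsection{The upper bound for invariant measures}

Here $f_j=f_j(\theta)=\theta_j/\sum_i\theta_i\chi_{i,j}\leq1$. We may discard the indices with $\theta_j=0$.

If $\beta=d/2$, then $\chi_{i,j}\chi_{j,i}=1$ for all $i,j$. Applying the arithmetic-geometric mean inequality to the terms $(i,j)$ and $(j,i)$ gives
\[
\sum_jf_j=\sum_{i,j}f_j^2\,\frac{\theta_i\chi_{i,j}}{\theta_j}\geq\sum_{i,j}f_if_j=\Big(\sum_jf_j\Big)^2 .
\]
Therefore
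\begin{equation}\label{stat1}
\sum_jf_j\leq1 .
\end{equation}

Now let $\beta>d/a$. Take any $a$ distinct indices $j_1,\dots,j_a$ in cyclic order, and put $j_{a+1}=j_1$. The cyclic gaps between consecutive indices sum to $d$, so
\[
\prod_{l=1}^af_{j_l}\leq\prod_{l=1}^a\frac{\theta_{j_l}}{\theta_{j_{l+1}}\chi_{j_{l+1},j_l}}=\rho^{d-a\beta}.
\]
Hence at most $a-1$ of the numbers $f_j$ exceed $\rho^{d/a-\beta}$, and
\begin{equation}\label{stat2}
\sum_jf_j\leq a-1+d\rho^{d/a-\beta}.
\end{equation}

\subsection{The lower bound}

Consider the sequence of types made of consecutive runs, where for $n\geq0$ the $n$th run has length $\rho^n$ and type $n$ modulo $d$. We read the subscript of $E_n$ modulo $d$.

\begin{lma}\label{runs}
If $0<s\leq\rho^n$, then $E_n(s)\geq s-2d\rho^{n-d+\beta}$.
\end{lma}

\begin{proof}
Let $j$ be the residue of $n$. Runs of type $j$ add the same amount to $L_j$ as to the sum defining $E_j$. If $n'\equiv j$ and $1\leq r\leq d-1$, then run $n'+r$ adds $\rho^{n'+r}\rho^{\beta-r}=\rho^{n'+\beta}$ to $L_j$ and nothing to that sum. So until the end of run $n$ the difference between the two is at most
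\[
(d-1)\sum_{l\geq1}\rho^{n-ld+\beta}\leq2d\rho^{n-d+\beta}.
\]
By the end of run $n$ we have $L_j\geq\rho^n\geq s$, so position $n_j(s)$ occurs no later than this.
\end{proof}

Let $\rho^{m-1}<s\leq\rho^m$ with $m\geq1$. For part (i), apply Lemma \ref{runs} to $E_m(s)$ and to $E_{m-1}(\rho^{m-1})\leq E_{m-1}(s)$. Since $d\geq3$, for large $\rho$ we get
\[
\sum_jE_j(s)\geq s+\rho^{m-1}\big(1-4d\rho^{1-d/2}\big)\geq\Big(1+\frac1{2\rho}\Big)s .
\]
Together with \eqref{stat1} and Lemma \ref{basic}, this gives $\hd F>\dd F$ when $M$ is large.

For part (ii) we may assume that $b<d$. Apply Lemma \ref{runs} to the $d-b$ integers $n=m,\dots,m+d-b-1$. For each of them $\rho^{n-d+\beta}\leq\rho^{\beta-b}s$, so
\[
\sum_jE_j(s)\geq(d-b)\big(1-2d\rho^{\beta-b}\big)s .
\]
Together with \eqref{stat2} and Lemma \ref{basic}, this gives the required bounds on taking first $\rho$ and then $M$ large.

\subsection{The irreducible examples}

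Apply the construction of Section \ref{construction} with only two types: the type $0$ above, and a type $*$ with $\chi_{*,j}=1$ and $h_{*,j}=0$ for all $j$. There is a single letter of type $*$. Precompose its map with the permutation matrix $P$ given by $Pe_j=e_{j+1}$. The first level boxes are unchanged, so the system is strongly separated.

Let $D$ be the linear part of the letters of type $0$. Since $\beta\neq1$, the smallest diagonal entry of $D$ is a simple eigenvalue. A subspace invariant under $D$ and $P$ is therefore invariant under one coordinate projection and, conjugating by powers of $P$, under all of them. So it is a coordinate subspace invariant under $P$, and the system is irreducible.

As in \cite{FJJ}, we keep track of the accumulated permutation. In an infinite word, relabel a letter of type $0$ as having type $r\in\Z/d\Z$ if the number of earlier letters $*$ is $r$ modulo $d$. Such a letter contracts the $j$th axis with exponent $\chi_{0,j-r}=\chi_{r,j}$, and its only non-trivial digit acts on the $r$th axis. Thus facts (a) and (b) in the proof of Lemma \ref{basic} hold for every sequence of relabelled types which occurs, and so does Lemma \ref{basic}(i).

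For any invariant measure $m$, the skew product over the shift which counts the letters $*$ modulo $d$ preserves the product of $m$ with the uniform measure on $\Z/d\Z$. By the ergodic theorem the frequencies of the relabelled types converge almost surely, so Lemma \ref{basic}(ii) holds as well.

The type $*$ only enlarges the denominators of the $f_j$, so \eqref{stat1} and \eqref{stat2} remain valid. For the lower bound, insert one letter $*$ between consecutive runs. This changes the estimate in Lemma \ref{runs} by at most $n$, which is $O(\log s)$ wherever the lemma is used. The theorem follows. \qed

\section{Proof of Theorem \ref{converse}}

Let $D=\dd F$ and $\delta=1-D/k\geq0$. For a probability vector $p$ on $\I$ define
\[
\chi_p(J)=\sum_{j\in J}\chi_j(p),\qquad\Delta_p(J)=\chi_p(J)-h_p(J).
\]
The distinct maps on the $j$th axis have contraction ratios whose absolute values sum to at most one, so $h_p(\{j\})\leq\chi_j(p)$. By the standard properties of entropy, $\Delta_p(J)$ is therefore increasing and supermodular in $J$, and it is continuous and convex in $p$.

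\begin{lma}\label{dual}
For every set $I$ of $k$ axes there is a non-zero vector $y^I\in[0,\infty)^d$, supported on $I$, such that
\[
\widehat{\Delta_p}(y^I)\geq\delta\,y^I\cdot\chi(p)\qquad\text{for all }p .
\]
\end{lma}

\begin{proof}
We claim that for every $p$ there is a non-empty $J\subseteq I$ with $\Delta_p(J)\geq\delta\chi_p(J)$. If not, then $h_p(J)>(D/k)\chi_p(J)$ for all such $J$. Put $J_t=\{j\in I:1/\chi_j(p)>t\}$. By Proposition \ref{LY} and the monotonicity of $h_p$,
\[
D\geq\widehat{h_p}(1/\chi(p))\geq\int_0^\infty h_p(J_t)\,dt>\frac Dk\int_0^\infty\chi_p(J_t)\,dt=D,
\]
a contradiction.

The functions $p\mapsto\Delta_p(J)-\delta\chi_p(J)$ are continuous and convex. By the claim and the minimax theorem there is a probability vector $(z_J)$, indexed by the non-empty subsets of $I$, such that
\[
\sum_Jz_J\Delta_p(J)\geq\delta\sum_Jz_J\chi_p(J)\qquad\text{for all }p .
\]
Put $y^I=\sum_Jz_J\mathbf 1_J$. The right side equals $\delta\,y^I\cdot\chi(p)$, and the left side is at most $\widehat{\Delta_p}(y^I)$ by superadditivity.
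\end{proof}

Write $\mathbb E_I$ for the average over all sets $I$ of $k$ axes. For $L\in(0,\infty)^d$, the $j$th entry of $y^I/(y^I\cdot L)$ is at most $1/L_j$, and it vanishes for $j\notin I$. Each axis belongs to a proportion $k/d$ of the sets $I$. So, entry by entry,
\[
\frac1L\geq\frac dk\,\mathbb E_I\frac{y^I}{y^I\cdot L}.
\]
Since $\widehat{\Delta_p}$ is increasing, homogeneous and superadditive, Lemma \ref{dual} gives
\[
\widehat{h_p}(1/L)=\sum_j\frac{\chi_j(p)}{L_j}-\widehat{\Delta_p}(1/L)\leq\sum_j\frac{\chi_j(p)}{L_j}-\frac{d\delta}{k}\,\mathbb E_I\frac{y^I\cdot\chi(p)}{y^I\cdot L}.
\]
The right side equals $\nabla\Psi(L)\cdot\chi(p)$, where
\[
\Psi(L)=\sum_j\log L_j-\frac{d\delta}{k}\,\mathbb E_I\log(y^I\cdot L).
\]
This function satisfies $\Psi(tL)=\Psi(L)+\alpha\log t$ with $\alpha=d-d\delta/k$.

Let $B=e^\ell$ and partition $\I^\ell$ according to the empirical distribution $p$ of the letters. There are $Q\leq(\ell+1)^{|\I|}$ classes. The class of $p$ has contraction vector $\chi(p)$ and, by the usual entropy bound for multinomial coefficients, it induces at most $B^{h_p(J)}$ maps on $\R^J$. So for each $\epsilon>0$, Lemma \ref{cover} applies with constants independent of $\ell$. It covers $F$ by cubes of sides $r_i\leq e^{-\ell}$ with
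\[
\sum_ir_i^{\alpha+2\epsilon}\leq(\ell+1)^{|\I|n_*}e^{-\epsilon\ell}.
\]
Letting $\ell\to\infty$ and then $\epsilon\to0$ gives $\hd F\leq\alpha$, as required. \qed

\end{document}
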